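\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PSL}{PSL}\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\PSp}{PSp}\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\supp}{supp}\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Lie}{Lie}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\C}{\mathbb C}
\newcommand{\nn}{\mathfrak n}

\begin{document}

\title[Word maps on classical groups of large rank]{Values of word maps on classical groups of large rank and surjectivity on $\PSp(2n,\C)$}
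\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $w$ be an element of a free group that is not a proper power, and $K$ an algebraically closed field of characteristic zero. We show that for every $\delta>0$ and all large $n$, each element of $\SL(n,K)$ whose eigenspaces have codimension at least $\delta n$ is a value of $w$. In symplectic and special orthogonal groups it suffices that the codimensions exceed a constant depending only on $w$. We deduce that a word that takes a minus unipotent value on $\SL(2,K)$ is surjective on $\PSp(2n,K)$ for all large $n$.
\end{abstract}
\maketitle

\section{Introduction}

It is a basic problem to decide which elements of an algebraic group are values of a given word; see the survey \cite{GKP}.

Let $F$ be the free group on $x_1,\dots,x_d$, and let $F^{(1)}$, $F^{(2)}$ be its first and second derived subgroups. A word $w\in F$ defines a map $G^d\to G$ for every group $G$. We write $w_G$ for its image and call the elements of $w_G$ the {\sl values} of $w$. By a theorem of Borel \cite{Bo}, this map is dominant if $w\ne1$ and $G$ is a connected semisimple algebraic group. The following question is asked in \cite[Problem 7]{KKMP} and \cite[Question 2.1(i)]{GKP}.

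\smallskip
{\bf Question.} Let $w$ be a word that is not a proper power, and $G$ a complex semisimple group of adjoint type. Is $w_G=G$?
\smallskip

Bandman and Zarhin \cite{BZ} proved that a word $w\notin F^{(2)}$ is surjective on $\PSL(2,\C)$ and takes all unipotent values in every semisimple group. Jezernik and S\'anchez \cite{JS} proved surjectivity on $\PSL(2,\C)$ for double commutators. For arbitrary words and large rank there are two kinds of results. Hui, Larsen and Shalev \cite{HLS} showed that every element of a compact simple group of large rank is a product of {\sl two} values. Schneider and Thom \cite{ST} showed that every element of a large unitary or finite classical group is {\sl close} to a value in the normalized rank metric.

Our aim is to solve the equation $w=g$ exactly, for a fixed word and a classical group of large rank. Throughout, $K$ is an algebraically closed field of characteristic zero and $V$ is a vector space over $K$. The {\sl support} of $g\in\GL(V)$ is the codimension of its largest eigenspace:
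$$\supp(g)=\min_{\lambda\in K}\rk(g-\lambda).$$
The trivial word counts as a square.

\begin{theorem}\label{A}
Assume that $w$ is not a proper power, and let $0<\delta\le1$. There is $n_0=n_0(w,\delta)$ with the following property. If $\dim V=n\ge n_0$ and $G$ is $\SL(V)$, $\Sp(V)$ or $\SO(V)$, then $w_G$ contains every $g\in G$ with $\supp(g)\ge\delta n$.
\end{theorem}

Nothing else is assumed about the eigenvalues or the Jordan form of $g$. For instance, its minimal polynomial may be quadratic.

\begin{theorem}\label{B}
Assume that $w$ is not a square. There is a constant $C=C(w)$ such that, for $G=\Sp(V)$ or $\SO(V)$ of any dimension, $w_G$ contains every $g\in G$ with $\supp(g)\ge C$.
\end{theorem}

Thus the complement of $w_G$ has dimension $o(n^2)$ in $\SL(V)$, and $O(n)$ in $\Sp(V)$ and $\SO(V)$. Squares have to be excluded, because the negative of a regular unipotent element of $\Sp(V)$ is not a square.

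For symplectic groups the remaining elements can be handled by one test in rank one. It is Property {\bf c} of \cite[Properties 1.1]{BZ}.

\begin{theorem}\label{C}
Assume that $\left(\begin{smallmatrix}-1&1\\0&-1\end{smallmatrix}\right)$ is a value of $w$ on $\SL(2,K)$. Then $w$ is surjective on $\PSp(2n,K)$ for all sufficiently large $n$.
\end{theorem}

This answers the Question for such words and all but finitely many groups of type $C$. We do not settle the Question in full. Our method says nothing in small rank, and in types $A$, $B$, $D$ it leaves out the elements of small support. We know no word other than a square that fails the hypothesis of Theorem~\ref{C}, but we have not proved that there is none.

The idea is to degenerate the word map into a product of independent unipotent factors. The degeneration is described in Section~\ref{stat} and constructed in Section~\ref{prf}. It rests on an ordering of the prefixes of $w$ that comes from the theory of one-relator groups; orderings of this kind are used in \cite{Ho}, \cite{HW}, \cite{LW}. The limiting equation is solved with a block form of the Gauss decomposition of Sourour \cite{So} and Ellers--Gordeev \cite{EG}, which we prove in Section~\ref{gauss}. Theorems~\ref{A} and~\ref{B} are proved in Sections~\ref{large} and~\ref{forms}. In Section~\ref{psp} we prove Theorem~\ref{C}. There we use the Magnus embedding, as in \cite{BZ}, together with monomial matrices, as in \cite{ET}, \cite{ST}. The last section gives criteria and examples.

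\section{Gauss decomposition with prescribed blocks}\label{gauss}

Let $h\in\GL(r,K)$ and $\mu\in K^*$. We say that $h$ {\sl reduces to} $h'\in\GL(r-1,K)$ {\sl at} $\mu$ if $h$ is conjugate to
$$\begin{pmatrix}\mu&\phi\\ \psi&h'+\mu^{-1}\psi\phi\end{pmatrix}$$
for a row $\phi$ and a nonzero column $\psi$. A matrix is {\sl cyclic} if it has a cyclic vector, i.e., if all its eigenspaces are lines.

\begin{lemma}\label{pivot}
Let $h\in\GL(r,K)$ and $\mu\in K^*$.

{\rm(a)} If $\supp(h)\ge4$ and $r\ge6$, then $h$ reduces at $\mu$ to a matrix of support at least $4$.

{\rm(b)} If $h$ is cyclic, $r\ge2$ and $\mu y_1\cdots y_{r-1}=\det h$, then $h$ reduces at $\mu$ to a matrix with eigenvalues $y_1,\dots,y_{r-1}$.
\end{lemma}

\begin{proof}
Take a vector $e$ that is not an eigenvector and a covector $\pi$ with $\pi e=1$, $\pi he=\mu$. In the decomposition $Ke\oplus\ker\pi$ the matrix $h$ has the above form, and
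$$\rk(h-\lambda+\lambda e\pi)=1+\rk(h'-\lambda),\qquad \det(h-\lambda+\lambda e\pi)=\mu\det(h'-\lambda).$$

(a) Choose $e$ general. For each eigenvalue $\lambda$ of $h$ we then have $e\notin\mathrm{im}(h-\lambda)$, and $(h-\mu)e$ does not span $\ker(h-\lambda)$, since $\rk(h-\mu)\ge2$. The admissible covectors $\pi$ form an affine space that spans the annihilator of $(h-\mu)e$. Hence a general one vanishes on no eigenspace of $h$. It follows that $\rk(h'-\lambda)=\rk(h-\lambda)\ge4$ for each eigenvalue $\lambda$ of $h$. For all other $\lambda$ we have $\rk(h'-\lambda)\ge r-2\ge4$.

(b) Let $e$ be a cyclic vector. For an arbitrary covector $\pi$,
$$\det(h-\lambda+\lambda e\pi)=\det(h-\lambda)+\lambda\,\pi\,\mathrm{adj}(h-\lambda)\,e .$$
As $\pi$ varies, $\pi\,\mathrm{adj}(h-\lambda)e$ runs through all polynomials in $\lambda$ of degree less than $r$. So we can make this determinant equal to $\mu\prod(y_i-\lambda)$. The coefficient of $\lambda^r$ gives $\pi e=1$, and then that of $\lambda^{r-1}$ gives $\pi he=\mu$.
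\end{proof}

By a {\sl plane} we mean a non-scalar invertible $2\times2$ matrix. A matrix {\sl has $r$ planes} if it is conjugate to the direct sum of $r$ planes and a diagonal matrix. Its support is then at least $r$.

\begin{proposition}\label{block}
Let $L=D_1\oplus\dots\oplus D_k$, where $k\ge8$ and all $D_i$ have dimension $b$. Let $U^+$, $U^-$ be the groups of block upper and lower unitriangular matrices, and let $\Delta=\bigoplus\Delta_i$ be block diagonal, invertible and diagonalizable. Assume that $h\in\GL(L)$ has $4b$ planes and $\det h=\det\Delta$.

Then $h$ is conjugate to a matrix $uv\Delta$, with $u\in U^+$, $v\in U^-$, that commutes with no non-scalar block diagonal matrix. The same is true with $vu\Delta$ in place of $uv\Delta$.
\end{proposition}

\begin{proof}
Call a matrix on $D_i\oplus\dots\oplus D_k$ {\sl attained} if it is conjugate to $v\Delta u$ on this space, where the only block diagonal matrices commuting with both $u$ and $v$ are scalars. It suffices to show that $h$ is attained. Indeed, $v\Delta u$ is conjugate to $uv\Delta$ and equal to $v(\Delta u\Delta^{-1})\Delta$. These factorizations are unique, so a block diagonal matrix that commutes with the product commutes with each factor.

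{\bf Step 1.} Suppose that $h_c$ reduces to $h'_c$ at the $c$-th eigenvalue of $\Delta_i$ for $c=1,\dots,b$, and that $\bigoplus h'_c$ is attained, with factors $u'$, $v'$. Then $\bigoplus h_c$ is conjugate to $v\Delta u$, where
$$v=\begin{pmatrix}1&0\\ \Psi&v'\end{pmatrix},\qquad u=\begin{pmatrix}1&\Phi\\0&u'\end{pmatrix},$$
and $\Psi$ is injective. Hence $\bigoplus h_c$ is attained.

{\bf Step 2.} Consider the last three blocks. The condition on the commutant of $(u,v)$ is open. It holds if $u_{12}=u_{23}=1$ and $u_{13}$, $v_{31}$ generate the matrix algebra. The condition that $v\Delta u$ have distinct eigenvalues is also open. It too can be satisfied: diagonalize $\Delta$, split the space into $b$ pieces of dimension $3$, and apply Lemma~\ref{pivot}(b) twice on each piece. So some matrix $y$ with $3b$ distinct eigenvalues is attained. Write $y=y_1\oplus\dots\oplus y_b$ with summands of size $3$.

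{\bf Step 3.} Write $h$ as a direct sum of $b$ matrices of size $k$, each with $4$ planes. By Lemma~\ref{pivot}(a) we reduce them at the eigenvalues of $\Delta_1,\dots,\Delta_{k-5}$ to matrices of size $5$ and support $4$. These are cyclic.

Let $\omega_c$ be the determinant that the $c$-th matrix has after one more reduction. Let $\omega'_c$ be $\det y_c$ times the $c$-th eigenvalue of $\Delta_{k-3}$. Since $\prod\omega_c=\prod\omega'_c$, there are $z_c\in K^*$, $c\in\Z/b$, with $\omega'_c=\omega_cz_{c+1}/z_c$. By Lemma~\ref{pivot}(b) we reduce the $c$-th matrix to $(z_c)\oplus t_c$, where $t_c$ has three distinct eigenvalues, different from $z_c$ and $z_{c+1}$. Regroup the direct sum into the cyclic matrices $(z_{c+1})\oplus t_c$. They have determinants $\omega'_c$, so they reduce to the $y_c$. By Step 1, $h$ is attained.
\end{proof}

\section{Degeneration of a word map: Statements}\label{stat}

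In Sections~\ref{stat}--\ref{large} the word $w$ is not a proper power. We may assume that $w\in F^{(1)}$. Indeed, substituting $[x_i,x'_i]$ for each $x_i$, with new letters $x'_i$, can only shrink the set of values. The new word is not a proper power, by the normal form in the free product of the groups $\langle x_i,x_i'\rangle$. In particular, $w$ now has the same values on $\GL(V)$ and on $\SL(V)$.

We may also assume that $w$ is cyclically reduced and that $x_1^{\pm1}$ occurs in it $m\ge2$ times. Then
\begin{equation}\label{fox}
w(x_1z,x_2,\dots,x_d)=\Big(\prod_{j=1}^m p_jz^{\varepsilon_j}p_j^{-1}\Big)\,w(x_1,\dots,x_d).
\end{equation}
Here $\varepsilon_j=\pm1$ is the exponent of the $j$-th occurrence. The word $p_j$ is the prefix of $w$ that ends just after this occurrence if $\varepsilon_j=1$, and just before it if $\varepsilon_j=-1$. Put $q_{jk}=p_kp_j^{-1}$.

\begin{proposition}\label{heights}
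There are integers $S,R\ge1$ and a map $\sigma\mapsto j(\sigma)$ from $\{\pm1\}^S$ to $\{1,\dots,m\}$, with $j(\sigma)\ne j(-\sigma)$, such that the following holds. For every $N\ge1$ there are a finite quotient $Q$ of $F$, in which $w\neq1$, and a map $y=(y_1,\dots,y_S):Q\to(\Z/N)^S$ with two properties.

{\rm(a)} All fibers of $y$ have the same size, and $y(w\alpha)=y(\alpha)$ for all $\alpha\in Q$.

{\rm(b)} Let $j=j(\sigma)$ and $k\ne j$. There are an index $s$ and an integer $\varphi$ with $0<-\sigma_s\varphi\le R$ such that for all $\alpha\in Q$
$$y_r(q_{jk}\alpha)=y_r(\alpha)\quad(r<s),\qquad y_s(q_{jk}\alpha)=y_s(\alpha)+\varphi .$$
\end{proposition}

Fix $N$, $Q$ and $y$.

\begin{definition}
A {\sl brick} is a representation of $F$ with a basis $e_\alpha$, $\alpha\in Q$, such that $x_ie_\alpha=c_{i,\alpha}e_{x_i\alpha}$, together with a function $\psi:\Z/N\to\Q$. We call $c=(c_{i,\alpha})\in(K^*)^{d|Q|}$ the {\sl weights} and $\psi$ the {\sl profile}. The dual representation is a brick with weights $c^{-1}$, and we give it the profile $-\psi$.

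A {\sl cycle} is the span of the vectors $e_{w^i\alpha}$, $i\in\Z$, for some $\alpha\in Q$. Its {\sl slopes at level $s$} are the numbers
$$\psi(y_s(\alpha)+i+1)-\psi(y_s(\alpha)+i),\qquad |i|\le R .$$
\end{definition}

\begin{lemma}\label{cycle}
Let $o$ be the order of $w$ in $Q$. On each cycle $w$ is diagonalizable, and its eigenvalues are the $o$-th roots of $\chi(c)$, where $\chi$ is a nontrivial character of the torus of weights.
\end{lemma}

Let $G$ be $\SL(V)$, $\Sp(V)$ or $\SO(V)$. By the {\sl class} of an element we mean its orbit under $\GL(V)$, $\Sp(V)$ or $\mathrm O(V)$, respectively. The set $w_G$ is a union of classes.

\begin{definition}
For $G=\SL(V)$, a {\sl marked representation} $\rho$ of $F$ on $V$ is a direct sum of bricks and of an arbitrary representation $E$. For $G=\Sp(V)$ or $\SO(V)$ we require that $V=(V'\oplus V'^*)\perp E$, where $V'$ is a totally isotropic sum of bricks, and that $\rho(F)\subset G$. All slopes of $E$ are declared to be $0$.

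Let $A$, $A'$ be sums of cycles and subspaces of $E$. We write $A>_\sigma A'$ if $\sigma_s(a-a')>0$ whenever $a$ and $a'$ are slopes at the same level $s$ of summands of $A$ and $A'$. If this holds for some $\sigma$, we call $A$ and $A'$ {\sl comparable}.
\end{definition}

Let $\mathfrak r\subset\Lie G$ be the space of logarithmic derivatives $\dot\rho(w)\rho(w)^{-1}$ obtained by varying the weights and the representation on $E$, within marked representations.

\begin{theorem}\label{degen}
Let $\rho$ be a marked representation. There are nilpotent associative subalgebras $\nn_1,\dots,\nn_m$ of $\End(V)$ with the following properties.

{\rm(a)} If each of $A$, $A'$ is a cycle or $E$, and $A>_\sigma A'$, then $\Hom(A',A)\subset\nn_{j(\sigma)}$.

{\rm(b)} Let $n_j\in G\cap(1+\nn_j)$. Put $a_j=n_1\cdots n_{j-1}$ and $g_0=a_{m+1}\rho(w)$. For $\xi\in\Lie G$ put $\xi_j=a_j^{-1}\xi a_j$. Assume that the conditions
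\begin{equation}\label{obstr}
\xi g_0=g_0\xi,\qquad \tr(\xi_j\nn_j)=0\ \ (1\le j\le m),\qquad \tr(\xi_{m+1}\mathfrak r)=0
\end{equation}
imply $\xi=0$. Then $w_G$ contains every class that has $g_0$ in its closure.
\end{theorem}

\section{Degeneration of a word map: Proofs}\label{prf}

We use three known theorems. Let $\Gamma$ be the quotient of $F$ by the normal closure of $w$.
\begin{itemize}
\item No nonempty proper subword of $w$ is trivial in $\Gamma$ (Weinbaum \cite{We}).
\item Since $w$ is not a proper power, every nontrivial finitely generated subgroup of $\Gamma$ maps onto $\Z$ (Brodskii \cite{Br}, Howie \cite{Ho}).
\item Finitely generated subgroups of $F$ are closed in the profinite topology (M.~Hall \cite{Ha}).
\end{itemize}

\begin{proof}[Proof of Proposition \ref{heights}]
For $j<k$ the word $p_j^{-1}p_k$ is a nonempty proper subword of $w$, because $w$ is cyclically reduced. Hence $q_{jk}\ne1$ in $\Gamma$ for $j\ne k$.

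We define equivalence relations $\sim_s$ on $\{1,\dots,m\}$. Under $\sim_0$ all indices are equivalent. If $\sim_{s-1}$ is not equality, put
$$H_s=\langle\, w,\ q_{jk}\ (j\sim_{s-1}k)\,\rangle\subset F .$$
This group has nontrivial image in $\Gamma$, so there is a surjection $\varphi_s:H_s\to\Z$ with $\varphi_s(w)=0$. Declare $j\sim_sk$ if $j\sim_{s-1}k$ and $\varphi_s(q_{jk})=0$. This relation is strictly finer than $\sim_{s-1}$, so after some number $S$ of steps we reach equality. Note that $H_{s+1}\subset\ker\varphi_s$. Let $R$ be the largest of the numbers $|\varphi_s(q_{jk})|$ with $j\sim_{s-1}k$.

The homomorphism $\sigma_s\varphi_s$ orders the $\sim_s$-classes within each $\sim_{s-1}$-class. Take the highest $\sim_1$-class, within it the highest $\sim_2$-class, and so on. This ends with an index $j=j(\sigma)$. If $k\ne j$ and $s$ is minimal with $j\not\sim_sk$, then $\sigma_s\varphi_s(q_{jk})<0$. In particular, $j(\sigma)\ne j(-\sigma)$.

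The subgroup $\varphi_s^{-1}(N\Z)$ is finitely generated and has finite index in $H_s$. By Hall's theorem there is a finite quotient $Q$ of $F$ such that $w\ne1$ in $Q$ and each $\varphi_s\bmod N$ factors through the image of $H_s$ in $Q$. Choosing a point in each $H_s$-orbit, we get $y_s:Q\to\Z/N$ with
$$y_s(h\alpha)=y_s(\alpha)+\varphi_s(h)\qquad(h\in H_s).$$
This gives (b) and the invariance under $w$. On an $H_s$-orbit the functions $y_1,\dots,y_{s-1}$ are constant, while $y_s$ takes all values equally often. By induction on $s$, the fibers of $y$ have equal size.
\end{proof}

\begin{proof}[Proof of Lemma \ref{cycle}]
Recall that $F/[H,H]$ is torsion-free for every normal subgroup $H$ of $F$. Indeed, $H/[H,H]$ is torsion-free. If $f\notin H$, then $f$ has nonzero image in the abelianization of the free group $H\langle f\rangle$, so no positive power of $f$ lies in $[H,H]$.

Let $H=\ker(F\to Q)$. The word $w$ permutes the $o$ basis lines of a cycle cyclically, and $w^o$ acts by a monomial $\chi(c)$. The exponents of this monomial form the homology class of the loop $w^o$ in the Cayley graph of $Q$. This is the class of $w^o$ in $H/[H,H]$. It is nonzero because $w\notin H$.
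\end{proof}

\begin{proof}[Proof of Theorem \ref{degen}]
We omit $\rho$ from the notation. Let $M$ be a large integer. Let $\Lambda$ be the operator that is zero on $E$ and acts on a brick with profile $\psi$ by
$$\Lambda e_\alpha=\Big(\sum_{s=1}^S M^{-s}\psi(y_s(\alpha))\Big)e_\alpha .$$
It commutes with $w$. The operators $\Lambda_{jk}=\Lambda-q_{jk}^{-1}\Lambda q_{jk}$ are diagonal on the bricks and zero on $E$. They depend neither on the weights nor on the representation on $E$. Let $\nn_j$ be the sum of the joint eigenspaces in $\End(V)$ of the operators $\mathrm{ad}\,\Lambda_{jk}$, $k\ne j$, for which all the eigenvalues are positive. This is a nilpotent associative algebra.

(a) Let $j=j(\sigma)$ and $k\ne j$, and take $s$, $\varphi$ from Proposition~\ref{heights}(b). The eigenvalue of $\Lambda_{jk}$ on $e_\alpha$ is $-\varphi\,a\,M^{-s}+O(M^{-s-1})$, where $a$ is an average of slopes at level $s$ of the cycle containing $e_\alpha$. Recall that $-\varphi\sigma_s>0$. So if $A>_\sigma A'$ and $M$ is large, the eigenvalues of $\Lambda_{jk}$ on $A$ exceed those on $A'$. This proves (a).

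(b) Multiply $\Lambda$ by a positive integer to make its eigenvalues integral. For $G=\Sp(V)$ or $\SO(V)$ we have $\Lambda,\Lambda_{jk}\in\Lie G$, so $\nn_j$ is stable under taking adjoints. Hence in all cases an element of $\Lie G$ is orthogonal to $\nn_j$, for the trace form, as soon as it is orthogonal to $\nn_j\cap\Lie G$. The latter is the Lie algebra of $N_j=G\cap(1+\nn_j)$.

For $t\in K^*$ and $n=(n_j)\in\prod N_j$ put
$$z=\prod_{j=1}^m p_j^{-1}t^{\Lambda}n_j^{\varepsilon_j}t^{-\Lambda}p_j,\qquad
\Theta(t,\rho,n)=t^{-\Lambda}\,w(x_1z,x_2,\dots,x_d)\,t^{\Lambda}.$$
Then $\Theta(t,\rho,n)\in w_G$. We have
$$t^{-\Lambda}p_kzp_k^{-1}t^{\Lambda}=\prod_{j=1}^m q_{jk}\,t^{\Lambda_{jk}}n_j^{\varepsilon_j}t^{-\Lambda_{jk}}\,q_{jk}^{-1}.$$
Each factor is polynomial in $t$. At $t=0$ the factors with $j\ne k$ equal $1$, and the factor with $j=k$ equals $n_k^{\varepsilon_k}$. By \eqref{fox}, $\Theta$ extends to a morphism defined also at $t=0$, and
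$$\Theta(0,\rho,n)=n_1\cdots n_m\,\rho(w).$$

Consider the map $(t,\gamma,\rho,n)\mapsto(t,\gamma\Theta(t,\rho,n)\gamma^{-1})$ to $\mathbb A^1\times G$, where $\gamma\in G$. At $t=0$, $\gamma=1$ and the given $\rho$, $n$, the derivatives in $\gamma$, $n$ and $\rho$ span, after right translation,
$$(1-\mathrm{Ad}\,g_0)\Lie G+\sum_j\mathrm{Ad}(a_j)\Lie N_j+\mathrm{Ad}(a_{m+1})\mathfrak r .$$
The orthogonal complement of this space is given by \eqref{obstr}, so it is zero. Thus the map is smooth at this point, and its image contains an open neighborhood of $(0,g_0)$. Any class with $g_0$ in its closure has an element $g$ such that $(0,g)$ lies in this neighborhood. Then so does $(t,g)$ for some $t\ne0$, and $g\in w_G$.
\end{proof}

\section{Word maps and elements of large support}\label{large}

We now prove Theorem~\ref{A}. Put $\nu=n$ if $G=\SL(V)$, and $\nu=\lfloor n/2\rfloor$ otherwise. For $h\in\GL(\nu,K)$ let $\hat h$ be $h$ in the first case, and $h\oplus h^{-T}$ or $h\oplus h^{-T}\oplus(1)$ in the second.

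We would like to use many bricks with distinct constant slopes, since Theorem~\ref{degen} would then produce the groups $U^\pm$ of Proposition~\ref{block}. But the increments of a profile sum to zero, so a small proportion of the cycles must have other slopes. Steps 2--4 arrange the bricks so that these cycles also have enough comparable partners.

\smallskip
{\bf Step 1. The target.} Let $\supp(g)\ge\delta n$. We claim that for large $n$ the closure of the class of $g$ contains some $\hat h$ such that $h$ has at least $\delta\nu/10$ planes.

Suppose first that all eigenvalues of $g$ have algebraic multiplicity at most $(1-\delta/2)n$. The closure contains the semisimple part of $g$, which we write as $\hat h$. In the presence of a form we put $\lambda$ and $\lambda^{-1}$ into $h$ as evenly as possible. Then $\supp(h)\ge\delta\nu/2-1$. By pairing off distinct eigenvalues we see that $h$ has at least $\supp(h)/2$ planes.

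Otherwise some eigenvalue $\lambda$ has algebraic multiplicity greater than $(1-\delta/2)n$, and $\lambda=\pm1$ in the presence of a form. On the generalized eigenspace, $g-\lambda$ has rank greater than $\delta n/2$. Its Jordan type therefore dominates $(2^{2r},1,\dots,1)$ with $r=\lfloor\delta n/8\rfloor$. Closures of nilpotent orbits are described by the dominance order \cite[Section 6.2]{CM}. So we can degenerate to this type, and to the semisimple part on the other generalized eigenspaces. This proves the claim.

Replacing planes by their semisimple parts, we may lower the number of planes at will.

\smallskip
{\bf Step 2. Types.} By a theorem of Erd\H os \cite{Er}, there is a finite tournament in which, for every set of at most $S$ vertices, some vertex beats all of them. Number its vertices $1,\dots,\ell-1$ and put $I_v=(v,v+1)$.

The {\sl cells} are the intervals $[i,i+1]$, for integers $-\ell\le i<\ell$, and the ray $(-\infty,-\ell]$. A {\sl type} is an $S$-tuple of cells. Let $T$ be the number of types. Two distinct types are {\sl adjacent} if their cells meet at every level. The resulting graph is connected.

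A type $\tau$ {\sl avoids} a vertex $v$ if none of its cells meets $I_v\cup(-I_v)$. It avoids all but at most $S$ vertices. Choose a vertex $v(\tau)$ that beats all the vertices not avoided by $\tau$. No two vertices beat each other and no vertex beats itself. So for any types $\tau$, $\tau'$, equal or not,
\begin{equation}\label{tour}
\tau\text{ avoids }v(\tau')\quad\text{or}\quad\tau'\text{ avoids }v(\tau).
\end{equation}
Choose pairwise disjoint open intervals $J_\tau\subset I_{v(\tau)}$.

\smallskip
{\bf Step 3. Profiles.} Let $N$ be large. Let $\theta:\Z/N\to\Z$ take successively the values
$$\ell-1,\ \ell-2,\ \dots,\ -\ell,\ \dots,\ \ell-2,\ \ell-1,$$
each on a run of $4R+3$ consecutive residues, and the value $\ell$ on all other residues. Let $i_0$ be the middle of the run with value $-\ell$. For rational $\kappa\in[1,\ell]$ define a profile $\psi_\kappa$ by $\psi_\kappa(0)=0$ and
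$$\psi_\kappa(i+1)-\psi_\kappa(i)=\min(\kappa,\theta(i))\qquad(i\ne i_0).$$
For large $N$ the remaining increment, at $i_0$, is less than $-\ell$.

We say that a cycle {\sl has type} $\tau$ if, for all $s$, its slopes at level $s$ lie in the $s$-th cell of $\tau$. In a brick with profile $\psi_\kappa$ every cycle has at least one type. In a brick with profile $\psi_\ell$, for any integers $i_1,\dots,i_S\in[-\ell,\ell]$ there is a cycle whose slopes at level $s$ all equal $i_s$; this follows from the surjectivity of $y$. So for any two adjacent types such a brick contains a cycle that has both.

Call a cycle {\sl good} if $\theta=\ell$ on $y_s(\alpha)+[-R,R]$ for all $s$. For the profile $\psi_\kappa$, all slopes of a good cycle equal $\kappa$. Let $b$ be the total dimension of the good cycles in a brick. By Proposition~\ref{heights}(a), $b/|Q|\to1$ as $N\to\infty$. We fix $N$, $Q$ and $y$ so that
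$$b\ge(1-\beta)|Q|,\qquad \beta=\frac{\delta}{20T}.$$
The choices in Steps 2 and 3 depend only on $w$ and $\delta$.

\smallskip
{\bf Step 4. The representation.} For each type $\tau$ take $k$ {\sl main} bricks, with profiles $\psi_\kappa$ for $k$ distinct values $\kappa\in J_\tau$. For each pair of adjacent types take four {\sl auxiliary} bricks with profile $\psi_\ell$. Let $V'$ be the sum of all these bricks, where $k$ is the largest integer for which $\dim V'\le\nu-4$.

If $G=\SL(V)$, write $V=V'\oplus E$, put $W_E=E$, and fix a maximal torus of $\SL(E)$. Otherwise write
$$V=(V'\oplus V'^*)\perp E,\qquad E=E_1\perp E_2\perp E_0 .$$
Here $E_1$ and $E_2$ have even dimensions at least $4$, and $E_0$ has dimension $n-2\nu\le1$ and carries the trivial representation. Fix maximal tori in the groups of $E_1$ and $E_2$, and write $E_1\perp E_2=W_E\oplus W_E^*$ with totally isotropic summands stable under them. In all cases $\rho(w)$ will act on $E$ through the chosen tori. Put $W=V'\oplus W_E$, so that $\dim W=\nu$.

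Let $L_\tau$ be the sum of the good cycles of the main bricks belonging to $\tau$. Assign every other cycle of $V'$, and also $W_E$, to one of the types that it has. For the four auxiliary bricks of a pair $\{\tau,\tau'\}$ make the same assignments, with one exception: one cycle that has both types goes to $\tau$ in the first two bricks and to $\tau'$ in the other two. Let $B_\tau$ be the sum of everything assigned to $\tau$. Then
$$W=\bigoplus_\tau W_\tau,\qquad W_\tau=B_\tau\oplus L_\tau .$$
We have
$$\sum_\tau\dim B_\tau\le\beta\nu+O(1),\qquad \dim L_\tau=kb\ge\frac{(1-\beta)\nu}{T}-O(1).$$
For large $n$ it follows that $kb\ge\dim B_\tau+8b$ and $\sum_\tau(\dim B_\tau+4b)\le\delta\nu/10$. By Step 1 we may therefore assume that $h=\bigoplus h_\tau$, where $h_\tau$ has size $\dim W_\tau$ and has $\dim B_\tau+4b$ planes.

Let $\mathcal P$ consist of these planes and their inverses. For $P\in\mathcal P$ and $r\in\Z$ there is at most one $\mu$ with $P-\mu\in KP^r$, because $P$ is not scalar. Let $\Sigma\subset K^*$ be a finite set, closed under inversion, that contains all such nonzero $\mu$ for $|r|\le3$ and the eigenvalues of all $P\in\mathcal P$. We choose $\rho$ so that
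\begin{equation}\label{dets}
\rho(w)|_W\text{ has no eigenvalue in }\Sigma,\qquad \det\rho(w)|_{W_\tau}=\det h_\tau\ \text{ for all }\tau .
\end{equation}

Give the main bricks general weights. By Lemma~\ref{cycle} their eigenvalues avoid $\Sigma$.

By Borel's theorem and generic smoothness, a general element of a maximal torus of a semisimple group is the value of $w$ at a point where the word map is a submersion. We use such points on $E$, or on $E_1$ and $E_2$, with eigenvalues outside $\Sigma$. We can also arrange that $\det\rho(w)|_W=\det h$. For $\SL(V)$ both sides equal $1$. In the other cases the contribution of each of $E_1$, $E_2$ ranges over a cofinite subset of $K^*$, and the product of two such subsets is $K^*$.

Finally, give the auxiliary bricks of $\{\tau,\tau'\}$ the weights $c,c',c^{-1},c'^{-1}$. Let $\chi$ be the character of the exceptional cycle. These bricks contribute $\chi(c)\chi(c')$ to the determinant on $W_\tau$, its inverse to the determinant on $W_{\tau'}$, and $1$ to all the others. As before, $\chi(c)\chi(c')$ can take any value in $K^*$ while the eigenvalues avoid $\Sigma$. Since the graph of types is connected, we obtain \eqref{dets}.

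\smallskip
{\bf Step 5. The solution of the limiting equation.} We construct the elements $n_j$ on each $W_\tau$ separately. In the presence of a form we extend them to $V$ by $n_j\mapsto\hat n_j$. We write $\pm$ for the constant sign vectors.

Write $L_\tau=D_1\oplus\dots\oplus D_k$ according to the main bricks, in decreasing order of $\kappa$. By Theorem~\ref{degen}(a),
$$U^+\subset1+\nn_{j(+)},\qquad U^-\subset1+\nn_{j(-)} .$$
By \eqref{tour}, $\tau$ avoids $v(\tau)$. Hence $B_\tau>_\sigma L_\tau$ for some $\sigma$, and
$$\Hom(L_\tau,B_\tau)\subset\nn_{j(\sigma)},\qquad\Hom(B_\tau,L_\tau)\subset\nn_{j(-\sigma)} .$$

Let $e_1,\dots,e_r$ be a basis of $B_\tau$ with $\rho(w)e_i=\mu_ie_i$. Let $P_1,\dots,P_r$ be the first $r$ planes of $h_\tau$. Replace each $P_i$ by the $1\times1$ matrix $(\det P_i/\mu_i)$. The resulting matrix $h'$ has size $kb$, has $4b$ planes, and has the same determinant as $\Delta=\rho(w)|_{L_\tau}$.

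Apply Proposition~\ref{block}, with $u$ and $v$ in the order of the indices $j(+)$ and $j(-)$. We may then assume that $h'$ is the matrix on $L_\tau$ given by that proposition. Let $f_i\in L_\tau$ span the summand of $h'$ that replaced $P_i$, and let $L^0$ be the sum of the remaining summands.

Place the factors $u$, $v$, $1+\Phi$, $1+\Psi$ at the indices $j(+)$, $j(-)$, $j(\sigma)$, $j(-\sigma)$, where $\Phi\in\Hom(L_\tau,B_\tau)$ and $\Psi\in\Hom(B_\tau,L_\tau)$. Let $n_j$ be the product of the factors placed at $j$. Moving $1+\Phi$ and $1+\Psi$ to the left past $u$ and $v$ changes $\Phi$ and $\Psi$ by invertible linear maps. So on $W_\tau$ we can make $g_0$ equal to
$$(1+\Phi)(1+\Psi)\big(\rho(w)|_{B_\tau}\oplus h'\big)\quad\text{or}\quad(1+\Psi)(1+\Phi)\big(\rho(w)|_{B_\tau}\oplus h'\big),$$
according to the order of $j(\sigma)$ and $j(-\sigma)$, with arbitrary $\Phi$ and $\Psi$.

Take $\Psi e_i=f_i$, $\Phi f_i=t_ie_i$ and $\Phi(L^0)=0$. On $\langle e_i,f_i\rangle$ the determinant of $g_0$ is $\det P_i$, and the trace is a nonconstant affine function of $t_i$. Choose $t_i$ so that the trace is $\tr P_i$. Then $t_i\ne0$, because $\mu_i$ is not an eigenvalue of $P_i$. So neither $e_i$ nor $f_i$ is an eigenvector of $g_0$, and $g_0$ is conjugate to $P_i$ on $\langle e_i,f_i\rangle$. Thus $g_0$ lies in the class of $\hat h$.

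The space $V$ is the direct sum of the subspaces $W_\tau$ and, in the presence of a form, $W_\tau^*$ and $E_0$. We call them {\sl parts}. Each part is preserved by $\rho(w)$ and all $n_j$, and has a decomposition $X=B_X\oplus L_X$. For $X=W_\tau^*$ this is $B_\tau^*\oplus L_\tau^*$, and for $X=E_0$ we put $B_X=0$. The parts and their duals have the following properties.

\begin{itemize}
\item[(i)] Each of $B_X$, $L_X$ is preserved by $\rho(w)$ and by all but at most one of the $n_j$.
\item[(ii)] $X$ is a $g_0$-invariant direct sum of a subspace of $L_X$ and of subspaces $\langle e_i,f_i\rangle$, on each of which $g_0$ is conjugate to an element of $\mathcal P$. The $e_i$ form a basis of $B_X$, the $f_i$ lie in $L_X$, and none of these vectors is an eigenvector.
\item[(iii)] For each $i$ there is $\mu_i\in K^*\setminus\Sigma$ such that $(g_0-\mu_i)e_i$ is a multiple of $f_i$ or of $g_0f_i$.
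\end{itemize}
Property (iii) is a computation with $2\times2$ matrices: the first of the two products above gives a multiple of $g_0f_i$, and the second a multiple of $f_i$. Passing to the dual interchanges the two shapes and inverts $\mu_i$.

\smallskip
{\bf Step 6. Transversality.} Let $\xi$ satisfy \eqref{obstr}. We must show that $\xi=0$. We use the following observation.
\begin{equation}\label{obs}
\begin{gathered}
\text{If $A$ is preserved by $\rho(w)$ and by all but at most one of the $n_j$,}\\
\text{then $a_jA\in\{A,\,g_0A\}$ for all $j$.}
\end{gathered}
\end{equation}
Indeed, $a_jA$ changes at most once as $j$ grows, and $a_{m+1}A=g_0A$.

{\sl The blocks between distinct parts vanish.} Let $\eta:X\to Y$ be such a block of $\xi$, and put $\eta_j=a_j^{-1}\eta a_j$. The slopes of $L_X$ and $L_Y$ lie in two of the disjoint intervals $J_\tau$, $-J_\tau$, $\{0\}$. So these spaces are comparable, and $\Hom(L_Y,L_X)\subset\nn_j$ for some $j$. By \eqref{obstr}, $\eta_j(L_X)\subset B_Y$.

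By \eqref{tour}, either $B_X$ is comparable with $L_Y$, or $B_Y$ is comparable with $L_X$. (This is trivial if one of the parts is $E_0$.) The second case turns into the first if we replace $\eta$ by its transpose $Y^*\to X^*$. So we may assume that also $\eta_{j'}(B_X)\subset B_Y$ for some $j'$. Since $\eta$ commutes with $g_0$, (i) and \eqref{obs} give
$$\eta(L_X)\subset g_0^{\,p}B_Y,\qquad \eta(B_X)\subset g_0^{\,p'}B_Y,\qquad |p|,|p'|\le1 .$$

Write $\eta e_i=g_0^{\,p'}e$ with $e\in B_Y$. By (iii), $(g_0-\mu_i)e\in g_0^{\,r}B_Y$ for some $r$ with $|r|\le3$. Suppose that $e$ has a nonzero component in one of the subspaces $\langle e',f'\rangle$ of $Y$. Then $(g_0-\mu_i)e'\in Kg_0^{\,r}e'$. As $e'$ is a cyclic vector of this subspace, we get $P-\mu_i\in KP^r$ for some $P\in\mathcal P$. This contradicts $\mu_i\notin\Sigma$.

Hence $\eta(B_X)=0$, and $\eta(X)$ is a $g_0$-invariant subspace of $g_0^{\,p}B_Y$. By (ii), $B_Y\cap g_0B_Y=0$. So $\eta=0$.

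{\sl The restriction of $\xi$ to $W_\tau$ is scalar.} By \eqref{obstr}, $\xi_{j(\sigma)}$ preserves $B_\tau$ and $\xi_{j(-\sigma)}$ preserves $L_\tau$. Since $\xi$ commutes with $g_0$, it follows from \eqref{obs} that every $\xi_j$ preserves both.

Each $n_j$ is block triangular on $B_\tau\oplus L_\tau$, and its block on $L_\tau$ is $u$, $v$ or $1$. Also $\xi_{j+1}=n_j^{-1}\xi_jn_j$ and $\xi_{m+1}=\rho(w)\xi\rho(w)^{-1}$. Therefore $\xi'=\xi|_{L_\tau}$ commutes with $h'$, and the restrictions of the $\xi_j$ to $L_\tau$ are obtained from $\xi'$ using only the factors $u$ and $v$.

By \eqref{obstr}, the restriction of $\xi_{j(\pm)}$ preserves the flag of $U^{\pm}$. Apply \eqref{obs} to the members of these two flags and to the factorization of $h'$. We find that $\xi'$ preserves both flags, so it is block diagonal. By Proposition~\ref{block} it is a scalar $\lambda_\tau$. Then $\xi-\lambda_\tau$ vanishes on $L_\tau+g_0L_\tau$, which is $W_\tau$ by (ii).

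{\sl The scalars vanish.} In the presence of a form, $\xi$ equals $-\lambda_\tau$ on $W^*_\tau$ and $0$ on $E_0$. The last condition in \eqref{obstr} now says that
$$\sum_\tau\lambda_\tau\,d\log\det\rho(w)|_{W_\tau}=0$$
for all variations of $\rho$ that keep $\rho(w)|_E$ in the chosen tori. Varying the weights $c$ of the auxiliary bricks, we get $\lambda_\tau=\lambda_{\tau'}$ for adjacent types. So all the $\lambda_\tau$ are equal. For $\SL(V)$ they vanish because $\tr\xi=0$. In the other cases we vary the representation on $E_1$, where the word map is a submersion, and again they vanish.

Thus $\xi=0$. By Theorem~\ref{degen}(b), $g\in w_G$. This proves Theorem~\ref{A}. \qed

\section{Symplectic and orthogonal groups}\label{forms}

An orthogonal direct sum of values of $w$ is a value of $w$. This lets us split off large eigenspaces.

\begin{lemma}\label{minus}
If $w\ne1$, there is an even number $e$ such that $-1$ is a value of $w$ on $\Sp(e,K)$ and on $\SO(e,K)$.
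\end{lemma}

\begin{proof}
The word $w$ survives in a finite $2$-group. Dividing by a suitable term of a chief series, we may assume that its image is central of order $2$. Induce the nontrivial character of $\langle w\rangle$ to get a representation $Y$, and take $Y\oplus Y^*$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Write $w=w_1^k$, where $k$ is odd and $w_1$ is not a proper power. Every $g\in G$ has a $k$-th root in $G$. To get it, take the unipotent root of the unipotent part, and choose roots of the eigenvalues compatibly with inversion, with $\pm1$ as the root of $\pm1$. The support of this root is at least $\supp(g)$. So we may assume that $w$ is not a proper power.

Splitting off the Jordan blocks of size $1$ with eigenvalue $\pm1$, we get a $g$-invariant decomposition
\begin{equation}\label{split}
V=V_0\perp V_+\perp V_- .
\end{equation}
Here $g=\pm1$ on $V_\pm$, and all eigenspaces of $g$ on $V_0$ have dimension at most $\frac12\dim V_0$.

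As long as the dimensions of $V_+$ and $V_-$ differ by at least $e$, split off a nondegenerate subspace of dimension $e$ from the larger one. On this subspace $g$ is a value of $w$, by Lemma~\ref{minus}. The space that remains has dimension
$$n'\ge\dim V_0+\min(\dim V_+,\dim V_-)\ge\supp(g).$$
On it $g$ has determinant $1$, and its eigenspaces have dimension at most $(n'+e)/2$. If $n'\ge3e$, the support of this restriction is at least $n'/3$. By Theorem~\ref{A} we can take $C=\max(3e,\,n_0(w,1/3))$.
\end{proof}

\section{Surjectivity on $\PSp(2n,K)$}\label{psp}

For fixed $w$ and $n$, the hypothesis and the conclusion of Theorem~\ref{C} are first-order statements about $K$. So in this section we may assume that $K=\C$.

\begin{proposition}\label{exp}
Let $w\ne1$. There is $M=M(w)$ such that, for every symplectic space $U$ and every $X\in\mathfrak{sp}(U)$, the element $\exp X\oplus1\oplus\dots\oplus1$ is a value of $w$ on $\Sp(U^M)$.
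\end{proposition}

\begin{proof}
If $w\notin F^{(1)}$, then for some $k\neq0$ all $k$-th powers are values, and $M=1$ works. Let $w\in F^{(1)}$.

{\bf Step 1.} There is a normal subgroup $H$ of finite index in $F$ with $w\in H^{(1)}\setminus H^{(2)}$. Indeed, put $H_0=F$ and $H_{i+1}=H_i^{(1)}H_i^2$. If $w\in H_i^{(2)}$, then $w\in H_{i+1}^{(1)}$. As $\bigcap H_i=1$, one of the $H_i$ has the required property.

{\bf Step 2.} Put $\Omega=F/H^{(1)}$. The Magnus embedding theorem says that an element of $F$ lies in $H^{(2)}$ if and only if all its Fox derivatives vanish in $\Z[\Omega]$ \cite{Fox}. So we may assume that $f=\partial w/\partial x_1$ is nonzero in $\C[\Omega]$. The group $\Omega$ is polycyclic-by-finite, and it is torsion-free by the proof of Lemma~\ref{cycle}. By the theorem of Farkas and Snider \cite{FS}, $\C[\Omega]$ has no zero divisors.

The ring $\C[\Omega]$ is a free right module of finite rank over the ring of Laurent polynomials $\C[H/H^{(1)}]$. Left multiplication by $f$ is injective, so its determinant is nonzero. Choose $\varphi:H\to\Z$ such that the substitution $h\mapsto t^{\varphi(h)}$ turns this determinant into a nonzero Laurent polynomial $D(t)$. Let $r$ be a power of $2$ so large that $D(t)$ is coprime to $t^r+1$. Let $H$ act on $\C[t]/(t^r+1)$ by $h\mapsto t^{\varphi(h)}$, and let $A$ be the induced $F$-module. Then $f$ acts invertibly on $A$.

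{\bf Step 3.} The operators $X$ and $-X$ are conjugate in $\GL(U)$, and therefore in $\Sp(U)$ \cite[Chapter IV]{SS}. Let $\gamma\in\Sp(U)$ satisfy $\gamma X\gamma^{-1}=-X$. Define $\Gamma_0\in\Sp(U^r)$ by
$$\Gamma_0(u_1,\dots,u_r)=(\gamma u_r,u_1,\dots,u_{r-1}).$$
Induce the representation $h\mapsto\Gamma_0^{\varphi(h)}$ from $H$ to $F$. We get $\rho:F\to\Sp(U^M)$ with $M=r\,|F/H|$. Since $w\in H^{(1)}$, we have $\rho(w)=1$.

The operators $\lambda_1X\oplus\dots\oplus\lambda_MX$ form a commutative Lie algebra normalized by $\rho(F)$. We may assume that $X\ne0$, and then this algebra is isomorphic to $A$ as an $F$-module. For $a\in A$ the definition of the Fox derivative gives
$$w\big(\exp(a)\rho(x_1),\rho(x_2),\dots,\rho(x_d)\big)=\exp(fa)\,\rho(w)=\exp(fa).$$
It remains to solve $fa=X\oplus0\oplus\dots\oplus0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
The matrix in the hypothesis is not a square in $\SL(2,\C)$, so $w$ is not a square. Let $C$ and $M$ be as in Theorem~\ref{B} and Proposition~\ref{exp}. Let $n\ge CM$ and $g\in\Sp(2n,\C)$. We show that $g$ or $-g$ is a value.

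By Theorem~\ref{B} we may assume that $\rk(g-\lambda)<C$ for some $\lambda$. The eigenspace of $\lambda$ is too large to be isotropic, so $\lambda=\pm1$. Changing the sign of $g$, we may assume that $\lambda=1$. Then the space $U=V_0\perp V_-$ of \eqref{split} has dimension at most $2C$, and $g=1$ on $U^\perp$.

On the generalized eigenspace of $-1$, the Jacobson--Morozov theorem gives a symplectic representation of $\SL(2,\C)$ that sends $\left(\begin{smallmatrix}1&-1\\0&1\end{smallmatrix}\right)$ to $-g$. Let $U_1$ be the sum of its irreducible summands of even dimension, and write $U=U_1\perp U_2$. The center of $\SL(2,\C)$ acts on $U_1$ by $\pm1$. So $g|_{U_1}$ is the image of $\left(\begin{smallmatrix}-1&1\\0&-1\end{smallmatrix}\right)$, and it is a value by hypothesis.

The irreducible summands of odd dimension have symplectic multiplicity spaces. Hence $U_2$ is the orthogonal sum of a space on which $g$ is unipotent and a space $Y\oplus Y^*$, where $Y$ and $Y^*$ are $g$-invariant and totally isotropic. As $\exp$ is surjective onto $\GL(Y)$, we get $g|_{U_2}=\exp X$ with $X\in\mathfrak{sp}(U_2)$.

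Finally, $\dim U^\perp\ge2C(M-1)\ge(M-1)\dim U_2$. By Proposition~\ref{exp}, the restriction of $g$ to $U_2\perp U^\perp$ is a value. Hence so is $g$.
\end{proof}

\section{Criteria and examples}

\begin{proposition}\label{crit}
In each of the following cases $w$ is surjective on $\PSp(2n,K)$ for all large $n$.

{\rm(a)} The function $\tr w+2$ on $\SL(2,K)^d$ has a zero at which its differential does not vanish.

{\rm(b)} $w\in F^{(1)}$, and the image of $w$ in the free abelian group $F^{(1)}/F^{(2)}$ is not divisible by $2$.
\end{proposition}

\begin{proof}
By Theorem~\ref{C} it suffices to find a non-scalar value of trace $-2$ in $\SL(2,K)$.

(a) The differential of the trace vanishes at $-1$, so the value at such a zero is not $-1$.

(b) The Fox derivatives embed $F^{(1)}/F^{(2)}$ in $\Z[F/F^{(1)}]^d$. The cokernel is the augmentation ideal, which is torsion-free. So some derivative of $w$ is nonzero modulo $2$. Evaluating $w$ on general upper triangular matrices, we obtain a nontrivial unipotent value in $\SL(2,\overline{\mathbb F}_2)$. This gives a point of the hypersurface $\tr w+2=0$ in the scheme $\SL_{2,\Z}^d$ at which $w$ is not scalar.

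By Borel's theorem, $\tr w$ is not constant in characteristic $2$. So a component of the hypersurface through this point dominates $\mathrm{Spec}\,\Z$. At a general $\overline\Q$-point of this component $w$ is not scalar.
\end{proof}

\begin{example}
The Engel words $[\dots[[x,y],y],\dots,y]$ satisfy Proposition~\ref{crit}(b), by the computation in \cite[Example 6.1]{BZ}.

Theorem~\ref{C} also applies to every word that is surjective on $\SL(2,\C)$. By \cite[Corollary 1.4]{BZ}, these include the words $x^{a_1}y^{b_1}\cdots x^{a_k}y^{b_k}$ with all $a_i\neq0$ and all $b_i>0$ that are not squares. By \cite[Theorem 9.1]{BZ}, they also include the word $[[x,[x,y]],[y,[x,y]]]$, which lies in $F^{(2)}$.
\end{example}

\end{document}
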